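\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\lct}{\mathrm{lct}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\gr}{\mathrm{gr}\,}

\begin{document}
\begin{center}
{\bf Tangent cones and symmetries of symplectic singularities}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.4cm}

\begin{abstract}
We characterise two classes of symplectic singularities in terms of the local ring alone, without assuming a grading or a group action. First, the tangent cone of a symplectic singularity is normal if and only if the singularity is, up to a smooth factor, a normal nilpotent orbit closure of a semisimple Lie algebra. Regularity of the tangent cone in codimension one characterises the normalisations of nilpotent orbit closures. This extends Beauville's theorem on minimal orbits to all nilpotent orbits. Second, for a symplectic singularity of dimension $2n$ without a smooth factor, the log canonical threshold of the maximal ideal is at most $n$. Equality holds if and only if the singularity is multiplicity free under a reductive group. We deduce this from a similar criterion for the zero fibre of a moment map.
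\end{abstract}

\begin{center}
{\bf Introduction}
\end{center}

Let $X$ be a normal complex variety with a symplectic form $\omega$ on $X_{reg}$ that extends to a regular 2-form on a resolution. The germ of $X$ at a point $0$ is called a {\em symplectic singularity} [Be]. Write $\m$ for the maximal ideal of $0$. The {\em tangent cone} is the scheme $\Spec \bigoplus_k \m^k/\m^{k+1}$.

The basic examples are the normalised closures of nilpotent orbits, and one would like to recognise them among all symplectic singularities. Beauville [Be] proved that an isolated symplectic singularity with smooth projectivised tangent cone is the closure of a minimal nilpotent orbit. Namikawa [Na 2] proved that a singular conical symplectic variety whose coordinate ring is generated in degree one is a nilpotent orbit closure. The first criterion is intrinsic but reaches only the minimal orbits. The second reaches all normal orbit closures but presupposes a special grading. Our first result is an intrinsic criterion for all orbits.
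\vspace{0.2cm}

{\bf Theorem (2.4)}. {\em Let $(X,0)$ be a symplectic singularity.}

(i) {\em Its tangent cone is regular in codimension one if and only if $(X,0)$ is the product of a smooth germ and the germ at the origin of the normalisation of a nilpotent orbit closure in a semisimple Lie algebra.}

(ii) {\em Its tangent cone is normal if and only if the same holds with a normal nilpotent orbit closure.}
\vspace{0.2cm}

Isomorphisms of germs are understood formally. By Artin approximation they give isomorphisms of the underlying analytic germs.

Nilpotent orbits are homogeneous. The next most symmetric spaces are the {\em multiplicity free} ones of Guillemin and Sternberg [G-S], on which a reductive group acts with coisotropic general orbits. They include the toric hyperk\"ahler varieties, whose characterisation is the subject of [Na 3]. The coisotropy condition is also the central one in the definition of hyperspherical varieties [BZSV]. We call a symplectic singularity multiplicity free if it is the vertex of a conical symplectic variety on which a connected reductive group of graded Poisson automorphisms acts with coisotropic general orbits. A single number detects this property.
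\vspace{0.2cm}

{\bf Theorem (4.1)}. {\em Let $(X,0)$ be a symplectic singularity of dimension $2n>0$ without a smooth factor. Then $\lct(\m)\le n$. Equality holds if and only if $(X,0)$ is multiplicity free.}
\vspace{0.2cm}

In other words, $(X,0)$ is multiplicity free exactly when $n$ general hyperplane sections through $0$ form a log canonical pair. In particular, a semi-log-canonical tangent cone forces such a group action (Corollary (4.2)).
\vspace{0.15cm}

{\bf Example 1}. For the Du Val singularities of types $A$, $D$, $E_6$, $E_7$, $E_8$, the number $\lct(\m)$ is $1$, $1/2$, $1/3$, $1/4$, $1/6$. Only type $A$ carries a Hamiltonian torus action, and only $A_1$ has a normal tangent cone.
\vspace{0.15cm}

{\bf Example 2}. Consider the symplectic hypersurfaces
$$a^2x+2aby+b^2z+(xz-y^2)^k=0 \qquad (k\ge 2)$$
discussed in [Na 1]. The group $SL_2$ acts with general orbits of codimension one, so $\lct(\m)=2$. The tangent cone $a^2x+2aby+b^2z=0$ is integral, but it is singular along the divisor $a=b=0$. Thus ``normal'' cannot be weakened to ``integral'' in Theorem (2.4).
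\vspace{0.15cm}

Theorem (4.1) rests on a statement about moment maps, which has content already for symplectic vector spaces.
\vspace{0.2cm}

{\bf Theorem (3.1)} (reductive case). {\em Let a connected reductive group $G$ act by graded Poisson automorphisms on a conical symplectic variety of dimension $2n>0$. The ideal of the zero fibre of the moment map has log canonical threshold at most $n$. Equality holds if and only if general $G$-orbits are coisotropic.}
\vspace{0.2cm}

We use the recent solution of Kaledin's conjecture [Ka 1] that symplectic singularities are conical. It was obtained under a global hypothesis by Namikawa and Odaka [N-O], and in general by Xu and Zhuang [X-Z 2]. For Theorem (4.1) we also use Odaka's K-polystability theorem [Od 1] and the main theorem of [Na 1]. These results are recalled in Section 1. They provide a grading, but they do not say when there are Hamiltonian symmetries.

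In Section 2 we show that the regular part of the tangent cone is always symplectic. If the tangent cone is normal, one is tempted to apply [Na 2] to it. For this one would need to know that it has canonical singularities, which is a case of Problem (7.1) of [Na 1]. We do not solve that problem. Instead we compare two gradings of the tangent cone and apply the residue theorem. In Section 3 we prove Theorem (3.1). One direction uses Deligne's theorem on logarithmic forms, and the other uses the Cartan decomposition. Section 4 proves Theorem (4.1), and Section 5 contains two problems.
\vspace{0.3cm}

{\bf 1. Conical models}
\vspace{0.15cm}

(1.1) A {\em conical symplectic variety} is an affine variety $X=\Spec R$ with symplectic singularities such that $R=\bigoplus_{i\ge0}R_i$, $R_0=\C$, and $\omega$ is homogeneous of some weight $l$. We put $\m=\bigoplus_{i>0}R_i$ and $\dim X=2n$. One has $l>0$ ([Na 1], Lemma (2.2)), and the Poisson bracket has degree $-l$. Let $\zeta$ be the Euler vector field and put
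$$\theta:=\tfrac1l\, i_\zeta\omega .$$
Then $d\theta=\omega$ and $\theta(\zeta)=0$. We fix a $\C^*$-equivariant projective resolution $\tilde X\to X$ that is an isomorphism over $X_{reg}$. Both $\zeta$ and $\omega$ are regular on $\tilde X$, hence so is $\theta$.

Let $v=\mathrm{ord}_E$ be a divisorial valuation of a function field over $\C$. For a rational $p$-form $\alpha$, let $v(\alpha)$ be its order as a section of $\Omega^p(\log E)$ at the generic point of $E$. Then
$$v(d\alpha)\ge v(\alpha),\qquad v(\alpha\wedge\beta)\ge v(\alpha)+v(\beta).$$
The number $v(\alpha)$ is unchanged when $v$ is extended, with rational values, to a finite extension field. For a divisorial valuation of $\C(X)$ we put $A(v):=v(\omega^n)$. If $v$ has a centre on $X$, this is its log discrepancy. The log canonical threshold of an ideal $J$ is
$$\lct(J)=\min A(v)/v(J),$$
where $v$ runs over the divisorial valuations with a centre on $X$ and $v(J)>0$. The valuation $\mathrm{wt}$ given by the lowest degree of a function has $A(\mathrm{wt})=nl$ (see the proof of [Na 1], Lemma (2.2)).

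We say that a symplectic singularity has {\em no smooth factor} if $\{\m,\m\}\subset\m$. This condition, the tangent cone and $\lct(\m)$ depend only on the formal germ.
\vspace{0.2cm}

{\bf Lemma (1.2)}. {\em A conical symplectic variety is the product of a symplectic vector space and a conical symplectic variety without a smooth factor.}
\vspace{0.15cm}

{\em Proof}. This is the graded form of the product decomposition of [Ka 1]. If $\{\m,\m\}\not\subset\m$, there are homogeneous $f,g\in\m$ with $\{f,g\}=1$. Their degrees are less than $l$. So $\{f,\cdot\}$ and $\{g,\cdot\}$ are commuting locally nilpotent derivations. It follows that $R=R'\otimes\C[f,g]$, where $R'$ is their common kernel. We then repeat the argument with $R'$. Q.E.D.
\vspace{0.2cm}

We quote four results. In them, a Fano cone is a log terminal affine variety with a good action of a torus $T$ and a Reeb vector $\xi$. We take $T$ to be generated by $\xi$, so that $\chi\mapsto\langle\chi,\xi\rangle$ is injective on characters.
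\vspace{0.15cm}

(A) ([X-Z 2], Theorem 6.2) Every symplectic singularity is formally isomorphic, with its form, to the vertex of a K-semistable Fano cone with a $T$-homogeneous symplectic form.

(B) ([L-X], [X-Z 1]) On a K-semistable Fano cone, $\mathrm{wt}_\xi$ is the unique minimiser of the normalised volume up to scaling. In particular it is invariant under every automorphism fixing the vertex.

(C) The cone in (A) is K-polystable ([Od 1], Theorem 1.2 and Corollary 1.3). The group of $T$-equivariant automorphisms of a K-polystable Fano cone is reductive ([Od 2]).

(D) ([Na 1], Theorem (3.1)) The graded automorphism group of a conical symplectic variety acts transitively on its symplectic forms of weight $l$.
\vspace{0.2cm}

{\bf Proposition (1.3)}. {\em A symplectic singularity of positive dimension without a smooth factor is the vertex of a conical symplectic variety $\Spec R$ such that}

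(i) {\em $R_i=0$ for $0<i<l$;}

(ii) {\em the group of graded Poisson automorphisms of $R$ is reductive.}
\vspace{0.15cm}

{\em Proof}. Take the cone in (A), and let $\tau$ be the character of $\omega$. Suppose that a nonzero $f\in\m$ has a character $\chi$ with $\langle\chi,\xi\rangle<\langle\tau,\xi\rangle$. Then $\{f,\cdot\}$ is a nonzero derivation which lowers weights and preserves $\m$. Its exponential is an automorphism which fixes the vertex and changes $\mathrm{wt}_\xi$. This contradicts (B). Therefore each homogeneous generator of $\m$ has $\chi=\tau$ or $\langle\chi-\tau,\xi\rangle>0$. The grading given by a multiple of a rational vector close to $\xi$ satisfies (i).

If this vector is close enough to $\xi$, it separates the finitely many characters that occur in $R$ up to the degree of the generators. Every graded automorphism then commutes with $T$. By (C), the graded automorphism group is reductive. Now consider the finite dimensional space of closed 2-forms $\omega'$ of weight $l$ on $X_{reg}$. The symplectic ones form the complement of the zero set of the polynomial
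$$\omega'\mapsto \omega'^{\,n}/\omega^n\in R_0=\C .$$
By (D), the orbit of $\omega$ is therefore affine. Its stabiliser is reductive by Matsushima's criterion. Q.E.D.
\vspace{0.3cm}

{\bf 2. The tangent cone}
\vspace{0.15cm}

In (2.1) and (2.3), $X=\Spec R$ is a conical symplectic variety with $R_i=0$ for $0<i<l$. Put $\gr R=\bigoplus\m^k/\m^{k+1}$ and
$$\mathcal X:=\Spec\bigoplus_{k\in\mathbf Z}\m^kt^{-k},$$
where $\m^k=R$ for $k\le0$. The map $t:\mathcal X\to\A^1$ is flat. Its central fibre $\mathcal X_0$ is the tangent cone, which has pure dimension $2n$, and $\mathcal X-\mathcal X_0=X\times\C^*$.

Let $\lambda$ be the $\C^*$-action on $\mathcal X$ for which $R_i$ has weight $i$ and $t$ has weight $l$. The class in $\gr R$ of an element of $\m^k\cap R_i$ has $\lambda$-weight $i-kl$, which is non-negative. The part of $\lambda$-weight zero is isomorphic to the subalgebra $S:=\C[R_l]$ of $R$. Thus
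$$\gr R=S\oplus N,$$
where $N$ is the ideal of positive $\lambda$-weight. It is generated by the classes of the generators of $R$ of degree $>l$.

The vanishing used in the next proof goes back to [Be]. Degenerations of $\omega$ along a filtration also play a central role in [N-O] and [X-Z 2].
\vspace{0.2cm}

{\bf Proposition (2.1)}. {\em On the smooth locus $\mathcal U$ of the map $t$, the relative 1-form $\theta/t$ is regular and $\lambda$-invariant, and its relative differential $\omega/t$ is non-degenerate.}
\vspace{0.15cm}

{\em Proof}. Let $C$ be a component of $\mathcal U\cap\mathcal X_0$. The rational map $\mathcal U\dashrightarrow\tilde X$ is defined at the generic point of $C$. The closure $Z$ of the image of $C$ lies over $0\in X$, so it is projective. It is also $\C^*$-stable.

A connected group acts trivially on the holomorphic forms of a projective manifold. Since $\theta$ has weight $l\neq0$, its pull-back to an equivariant resolution of $Z$ vanishes. Therefore $\theta$ is regular at the generic point of $C$ and restricts to zero on $C$. So $\theta/t$ has no pole along $C$ as a relative form, and it is regular on $\mathcal U$. Hence so is $\omega/t$.

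On the other hand, $\{\m^i,\m^j\}\subset\m^{i+j-1}$. So the bracket $t\{\cdot,\cdot\}$ is regular on $\mathcal X$. Its bivector is the inverse of $\omega/t$. Q.E.D.
\vspace{0.2cm}

The next lemma makes no assumption on the singularities in codimension two or more.
\vspace{0.2cm}

{\bf Lemma (2.2)}. {\em Let $\C^*$ act on an affine variety $C$ with non-negative weights on $\C[C]$. Let $U\subset C_{reg}$ be a stable open set whose complement has codimension at least $2$. If $U$ carries an invariant 1-form $\theta_0$ such that $d\theta_0$ is non-degenerate, then the action is trivial.}
\vspace{0.15cm}

{\em Proof}. We may replace $C$ by its normalisation. Suppose that the generating vector field $\eta$ is nonzero. The function $u:=\theta_0(\eta)$ extends to an invariant regular function on $C$. It is nonzero, because $du=-i_\eta d\theta_0\ne0$.

Let $p:C\to C_0:=\Spec\C[C]^{\C^*}$ be the quotient map, and identify $C_0$ with the fixed locus. Then $u=p^*(u|_{C_0})$. If $C_0$ were a divisor, it would meet $U$. Since $u$ vanishes on $C_0\cap U$, we would get $u=0$. So a general fibre $F$ of $p$ is a positively graded cone of dimension $k\ge2$. On $F$ the function $u$ is a nonzero constant, and $\dim(F-U)\le k-2$.

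Cutting $\mathbf P(F)$ by $k-2$ general hypersurfaces, we find an irreducible projective curve disjoint from $\mathbf P(F-U)$. Let $\Gamma$ be its normalisation, and let $W$ be the normalisation of the punctured cone over it. Then $W$ is a smooth surface which maps to $U$, and $W/\C^*=\Gamma$.

Choose a homogeneous function $f$ on $F$, of weight $m>0$, that is not identically zero on $W$. It has zeros on $W$, since a power of $f$ is a section of an ample line bundle on $\Gamma$. The rational 1-form
$$\frac{df}{f}-\frac mu\,\theta_0$$
on $W$ is invariant and vanishes on $\eta$. So it descends to $\Gamma$. As $\theta_0$ is regular on $W$, the residues on $\Gamma$ are non-negative and not all zero. This contradicts the residue theorem. Q.E.D.
\vspace{0.2cm}

The following fact is due to Namikawa ([Na 2], Part II). We include a short proof.
\vspace{0.2cm}

{\bf Lemma (2.3)}. {\em If $R$ is the normalisation of $S$, then the Lie algebra $\g:=R_l$ is semisimple and $\Spec S\subset\g^*$ is a nilpotent orbit closure.}
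\vspace{0.15cm}

{\em Proof}. Suppose that $V$ is a nonzero abelian ideal of $\g$, and put $J=VS$. Then $\{J^a,J^b\}\subset J^{a+b}$. So $\bigoplus_{k\in\mathbf Z}J^kt^{-k}$ is a Poisson algebra in which $t$ is central. The same is true of its normalisation [Ka 2].

Let $w$ be the order along a component of $\{t=0\}$ in the normalisation. At a general point of this component, choose analytic coordinates $z_0,\dots,z_{2n}$ with $t=z_0^e$. The Poisson bivector is holomorphic and annihilates $dz_0$. Hence $w(\omega^n\wedge dt/t)\le0$.

Now $w$ has a centre on $X\times\A^1$. It is not the order along $X\times\{0\}$, because $w(V)>0$. Since $X$ has canonical singularities, the pair $(X\times\A^1,X\times\{0\})$ is purely log terminal. So $w(\omega^n\wedge dt/t)>0$, a contradiction.

Thus $\g$ is semisimple. The variety $\Spec S$ is a Poisson subvariety of $\g^*$ and is generically symplectic. So it has a dense coadjoint orbit. This orbit is nilpotent because its closure contains $0$. Q.E.D.
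\vspace{0.2cm}

{\bf Theorem (2.4)}. {\em The tangent cone of a symplectic singularity is regular in codimension one (resp.\ normal) if and only if the singularity is the product of a smooth germ and the germ at the origin of a normalised (resp.\ normal) nilpotent orbit closure in a semisimple Lie algebra.}
\vspace{0.15cm}

{\em Proof}. A smooth factor multiplies the tangent cone by an affine space. By (A) and Lemma (1.2), we may assume that there is no smooth factor and that $n>0$.

Assume that the tangent cone is regular in codimension one. Take a model as in Proposition (1.3)(i). By Proposition (2.1), Lemma (2.2) applies to the action $\lambda$ on each irreducible component of $\mathcal X_0$. So $\lambda$ acts trivially on $(\mathcal X_0)_{red}$. This means that the ideal $N$ is nilpotent.

Hence $\gr R$ is a finite $S$-module. Then $R/R_lR$ has finite dimension, and $R$ is also a finite $S$-module. For the original grading, $R$ and $\gr R$ have the same Hilbert function. So they have the same rank over $S$. The rank of $\gr R$ is one, because $\mathcal X_0$ is generically reduced. Thus $R$ is the normalisation of $S$, and Lemma (2.3) applies. If the tangent cone is normal, then $N=0$, and so $R=S$.

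Conversely, let $R$ be the normalisation of $\C[\bar O]$ for a nilpotent orbit $O$, graded so that $l=1$. Then $\C[\bar O]\subset S\subset R$. So $O$ is an open subset of $\Spec S$ over which $S$ and $R$ agree, and its complement has codimension at least $2$.

Let $f\in R_k$ be a generator with $k\ge2$. Its homogeneous integral equation over $S$, of degree $d$ say, shows that $f^d\in\m^{d+1}$. So $N$ is nilpotent. Given a point of $O$, choose $g\in S_j$ which does not vanish there and satisfies $gR\subset S$. Then $gf\in S_{j+k}\subset\m^{j+2}$, so $gN=0$. Therefore $\mathcal X_0$ coincides with $O$ outside codimension $2$. Finally, a normal $\bar O$ is its own tangent cone. Q.E.D.
\vspace{0.3cm}

{\bf 3. The zero fibre of the moment map}
\vspace{0.15cm}

In this section $X=\Spec R$ is any conical symplectic variety of dimension $2n>0$. Let $G$ be a connected algebraic group of graded Poisson automorphisms, with Lie algebra $\g$. We regard $\eta\in\g$ as a vector field and put $\mu_\eta:=\theta(\eta)\in R_l$. Since $G$ preserves $\theta$,
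$$d\mu_\eta=-i_\eta\omega .$$
These functions define the moment map $\mu:X\to\g^*$. Let $I$ be the ideal they generate, and put $v(\mu):=\min_\eta v(\mu_\eta)$. If $G$ is trivial, then $\lct(I)=0$ and there is nothing to prove below. So we assume $G\neq1$.
\vspace{0.2cm}

{\bf Theorem (3.1)}. {\em One has $\lct(I)\le n$. If equality holds, then general $G$-orbits are coisotropic. The converse holds when $G$ is reductive.}
\vspace{0.2cm}

The inequality follows from $A(\mathrm{wt})=nl$ and $\mathrm{wt}(I)=l$. For the other two assertions we need two lemmas.
\vspace{0.2cm}

{\bf Lemma (3.2)}. {\em Let $J$ be an ideal generated by $I$ and a (possibly empty) finite set of homogeneous elements of degree $>l$. If $\lct(J)\ge n$, then $A(v)\ge n\,v(\mu)$ for every divisorial valuation $v$ of $\C(X)$, whether or not it has a centre on $X$.}
\vspace{0.15cm}

{\em Proof}. Let $s$ be a variable. Let $w$ be the monomial extension of $v$ to $\C(X)(s)$ with $w(s)=k$, where $k$ is a large integer. Let $\sigma$ be the automorphism which fixes $s$ and sends $f\in R_i$ to $s^if$. Put $w':=w\circ\sigma$.

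We have $w'(f)=ki+v(f)$ for $f\in R_i$. So, for large $k$, the divisorial valuation $w'$ has a centre on $X\times\A^1$, and
$$w'(J)=kl+v(\mu),\qquad w'(\omega^n\wedge ds/s)=knl+A(v).$$
Since $(X,J^n)$ is log canonical, so is $(X\times\A^1,(s)\cdot J^n)$. Thus $knl+A(v)\ge n(kl+v(\mu))$. Q.E.D.
\vspace{0.2cm}

Let $L$ be a function field over $\C$, and let $\cO\subset L$ be the ring of a divisorial valuation $v$. A point $y\in X_{reg}(L)$ defines a form $y^*\theta\in\Omega^1_{L/\C}$. A related computation over a discrete valuation ring is used by Kononenko [Kon] for varieties birational to $T^*G$.
\vspace{0.2cm}

{\bf Lemma (3.3)}. {\em Assume that $G$ is reductive. If $\mu(y)\in\g^*(\cO)$ and $b(y)\in\cO$ for all $b\in R^G$, then $v(y^*\theta)\ge0$.}
\vspace{0.15cm}

{\em Proof}. We are free to replace $L$ by a finite extension. We first perform the usual semistable reduction. Let $\Gamma$ be the closure of the orbit $G_L\cdot y$ in $X\times\Spec\cO$. As $G$ is reductive, the ring of invariant functions on $\Gamma$ is the image of $R^G\otimes\cO$. By assumption this image is $\cO$. So a uniformiser is not invertible on $\Gamma$, and $\Gamma$ has a non-empty special fibre. Take a one-dimensional integral subscheme of $\Gamma$ which meets both the special fibre and the orbit, and normalise it. After a finite extension we obtain
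$$y=g\cdot z,\qquad g\in G(L),\quad z\in X(\cO).$$

Let $t$ be a uniformiser. By the Cartan decomposition [I-M],
$$g=k_1\,\chi(t)\,k_2$$
with $k_1,k_2\in G(\cO)$ and a cocharacter $\chi$ of $G$. (The decomposition descends from the completion $\hat\cO$, because $G(\cO)$ is dense in $G(\hat\cO)$.) Put $z_1=k_2z$ and $y_1=k_1^{-1}y=\chi(t)z_1$. Then $z_1$, $\mu(z_1)$ and $\mu(y_1)$ are all defined over $\cO$.

For any $h\in G(L)$ and $x\in X_{reg}(L)$, the invariance of $\theta$ gives
$$(hx)^*\theta=x^*\theta+\langle\mu(x),h^{-1}dh\rangle .$$
Applying this twice, we get
$$y^*\theta=z_1^*\theta+\langle\mu(z_1),\chi\rangle\frac{dt}{t}+\langle\mu(y_1),k_1^{-1}dk_1\rangle .$$
The point $z_1$ lifts to $\tilde X(\cO)$, and $\theta$ is regular on $\tilde X$. So the first term is regular. The second is logarithmic and the third is regular. Q.E.D.
\vspace{0.2cm}

{\bf Proof of Theorem (3.1)}. For $x\in X_{reg}$, the kernel of $d\mu_x$ is $(\g x)^\perp$, and its image is the annihilator of the stabiliser $\g_x$. Let $e$ be the maximal dimension of an orbit. Let $M$ be the smooth locus of the closure of $\mu(X)$, so that $\dim M=e$. Let $X^0\subset X_{reg}\cap\mu^{-1}(M)$ be the open set of points whose orbit has dimension $e$. Then $\mu:X^0\to M$ is smooth.
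\vspace{0.15cm}

(a) {\em Assume that $\lct(I)=n$.} Let $\Phi\subset X^0$ be the fibre over a general point $\phi\in M$. For every $x\in\Phi$, the stabiliser $\g_x$ equals $\mathfrak h:=(T_\phi M)^\perp$. Choose a basis $\eta_1,\dots,\eta_e$ of $\g$ modulo $\mathfrak h$ whose first $r$ members form a basis of $\g_\phi$ modulo $\mathfrak h$. The kernel of $\omega|_\Phi$ at $x$ is
$$(\g x)^\perp\cap\g x=\g_\phi x,$$
which has the basis $\eta_1,\dots,\eta_r$. Write $\dim\Phi=r+2c$. We must show that $c=0$.

Define a volume form $\Omega$ on $\Phi$ by
$$\omega^n=d\mu_{\eta_1}\wedge\dots\wedge d\mu_{\eta_e}\wedge\Omega .$$
Embed $X^0$ in a smooth variety, proper over $M$, whose boundary is a simple normal crossing divisor. Each boundary component has $v(\mu)\ge0$, hence $A(v)\ge0$ by Lemma (3.2). As $\phi$ is general, it follows that $\Omega$ has logarithmic poles on a normal crossing compactification of $\Phi$.

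This property does not depend on the compactification. Choose a $G_\phi$-equivariant one. The fields $\eta_1,\dots,\eta_r$ extend to it and are tangent to the boundary. Therefore the $2c$-form
$$\beta:=i_{\eta_1}\cdots i_{\eta_r}\Omega$$
has logarithmic poles.

We claim that $\beta$ is a nonzero constant multiple of $\omega^c|_\Phi$. At each point, both are volume forms on $T_x\Phi/\g_\phi x$. The numbers
$$\omega(\eta_i,\eta_j)=\pm\langle\phi,[\eta_i,\eta_j]\rangle$$
do not depend on $x\in\Phi$. So, for $x,x'\in\Phi$, Witt's theorem gives a symplectic isomorphism $T_xX\to T_{x'}X$ which matches the vectors $\eta_i$. It then matches the covectors $d\mu_{\eta_i}$, the tangent spaces of $\Phi$, and the two forms. So their ratio is constant, as claimed.

If $c>0$, then $\omega^c|_\Phi=d(\theta\wedge\omega^{c-1})|_\Phi$ is a nonzero exact form with logarithmic poles. But global logarithmic forms inject into the cohomology of $\Phi$ ([De], Corollaire (3.2.13)). Hence $c=0$, that is, $(\g x)^\perp\subset\g x$.
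\vspace{0.15cm}

(b) {\em Assume that $G$ is reductive and general orbits are coisotropic.} We first show that $R^G$ is finite over $\mu^*\C[\g^*]^G$. Let $\psi:X\to\g^*/\!/G$ be the map induced by $\mu$. By a theorem of Losev [Lo], for a Hamiltonian action of a reductive group on a normal irreducible affine variety, all non-empty fibres of $\psi$ have the same dimension.

By coisotropy, a general orbit in $M$ has dimension $e-(2n-e)$. Each fibre of $\g^*\to\g^*/\!/G$ contains only finitely many orbits. Hence $\dim\psi(X)=2n-e$, and Losev's theorem gives $\dim\psi^{-1}(0)=e$. Every fibre of $X\to X/\!/G$ has dimension at least $e$. So the fibre of $X/\!/G\to\g^*/\!/G$ over $0$ is finite. The required finiteness follows from the graded Nakayama lemma.

Now let $v$ be a divisorial valuation of $\C(X)$ with a centre on $X$. Extend it to a finite extension $L$ containing an element $s$ with $l\,v(s)=v(\mu)$. Let $x\in X(L)$ be the generic point. Using the conical action, put $y:=s^{-1}\cdot x$. Then $\mu(y)=s^{-l}\mu(x)$ is defined over $\cO$. By the finiteness just proved, $b(y)\in\cO$ for all $b\in R^G$. So Lemma (3.3) gives $v(y^*\theta)\ge0$.

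Since $\theta(\zeta)=0$, we have $x^*\theta=s^l\,y^*\theta$. Therefore
$$v(\omega)\ge v(\theta)\ge v(\mu).$$
It follows that $A(v)\ge n\,v(I)$. This proves $\lct(I)\ge n$. Q.E.D.
\vspace{0.2cm}

{\bf Corollary (3.4)}. {\em Let $V$ be a symplectic representation of dimension $2n>0$ of a connected reductive group. Its general orbits are coisotropic if and only if the $m$-th jet scheme of $\mu^{-1}(0)$ has dimension at most $(m+1)n$ for every $m\ge0$.}
\vspace{0.15cm}

{\em Proof}. By Musta\c{t}\u{a}'s formula [Mu],
$$\lct(I)=2n-\sup_m\frac{\dim J_m(\mu^{-1}(0))}{m+1}.$$
Now apply Theorem (3.1). Q.E.D.
\vspace{0.2cm}

{\bf Remark}. These representations were classified by Knop [Kn]. For $V=W\oplus W^*$, the corollary is close to the characterisation of spherical varieties by orbits on formal loops ([G-N]). The proof above needs no invariant Lagrangian splitting.
\vspace{0.3cm}

{\bf 4. The threshold of the maximal ideal}
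\vspace{0.15cm}

{\bf Theorem (4.1)}. {\em Let $(X,0)$ be a symplectic singularity of dimension $2n>0$ without a smooth factor. Then $\lct(\m)\le n$. Equality holds if and only if $(X,0)$ is multiplicity free.}
\vspace{0.15cm}

{\em Proof}. Take the model of Proposition (1.3). Then $\mathrm{wt}(\m)\ge l$, so
$$\lct(\m)\le nl/\mathrm{wt}(\m)\le n .$$

Suppose that equality holds. Then $R_l\ne0$. Let $G$ be the identity component of the group of graded Poisson automorphisms. It is reductive by Proposition (1.3)(ii). The Hamiltonian vector field of any $f\in R_l$ has degree zero, so it belongs to $\g$. Therefore the functions $\mu_\eta$ fill $R_l$. Thus $\m$ is generated by $I$ and elements of degree $>l$. Lemma (3.2) with $J=\m$ gives $\lct(I)\ge n$. By Theorem (3.1), general $G$-orbits are coisotropic.

Conversely, suppose that a connected reductive group acts with coisotropic general orbits on some conical model. Since $I\subset\m$, Theorem (3.1) gives $\lct(\m)\ge\lct(I)=n$. Q.E.D.
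\vspace{0.2cm}

{\bf Corollary (4.2)}. {\em Let $(X,0)$ be as in Theorem (4.1). If its tangent cone is semi-log-canonical, then it is multiplicity free.}
\vspace{0.15cm}

{\em Proof}. We use the model of Proposition (1.3) and the notation of Section 2. Since $\mathcal X_0$ is reduced and its complement is normal, $\mathcal X$ is normal. Moreover $\mathcal X-\mathcal U$ has codimension at least $2$. By Proposition (2.1), the form $\omega^n\wedge dt/t^{n+1}$ generates $K_{\mathcal X}+\mathcal X_0$. By inversion of adjunction [Kaw], the pair $(\mathcal X,\mathcal X_0)$ is log canonical.

Let $v$ be a divisorial valuation centred at $0\in X$. Its monomial extension $w$ with $w(t)=v(\m)$ has a centre on $\mathcal X$. Hence
$$0\le w(\omega^n\wedge dt/t^{n+1})=A(v)-n\,v(\m).$$
So $\lct(\m)\ge n$, and Theorem (4.1) applies. Q.E.D.
\vspace{0.3cm}

{\bf 5. Problems}
\vspace{0.15cm}

The hypothesis of Theorem (2.4) concerns only points of codimension one, while that of Corollary (4.2) concerns all points of the tangent cone.
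\vspace{0.15cm}

{\bf Problem (5.1)}: {\em Is $(X,0)$ multiplicity free whenever its tangent cone has at worst normal crossings in codimension one?}
\vspace{0.15cm}

The integer $c$ in the proof of Theorem (3.1) measures how far an action is from being multiplicity free.
\vspace{0.15cm}

{\bf Problem (5.2)}: {\em What is the best lower bound for $n-\lct(I)$ in terms of $c$?}
\vspace{0.3cm}

\begin{center}
{\bf References}
\end{center}

[Be] Beauville, A.: Symplectic singularities, Invent. Math. {\bf 139} (2000), 541-549

[BZSV] Ben-Zvi, D., Sakellaridis, Y., Venkatesh, A.: Relative Langlands duality, arXiv:2409.04677

[De] Deligne, P.: Th\'eorie de Hodge II, Publ. Math. IH\'ES {\bf 40} (1971), 5-57

[G-N] Gaitsgory, D., Nadler, D.: Spherical varieties and Langlands duality, Mosc. Math. J. {\bf 10} (2010), 65-137

[G-S] Guillemin, V., Sternberg, S.: Multiplicity-free spaces, J. Differential Geom. {\bf 19} (1984), 31-56

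[I-M] Iwahori, N., Matsumoto, H.: On some Bruhat decomposition and the structure of the Hecke rings of $p$-adic Chevalley groups, Publ. Math. IH\'ES {\bf 25} (1965), 5-48

[Ka 1] Kaledin, D.: Symplectic singularities from the Poisson point of view, J. Reine Angew. Math. {\bf 600} (2006), 135-156

[Ka 2] Kaledin, D.: Normalization of a Poisson algebra is Poisson, Proc. Steklov Inst. Math. {\bf 264} (2009), 70-73

[Kaw] Kawakita, M.: Inversion of adjunction on log canonicity, Invent. Math. {\bf 167} (2007), 129-133

[Kn] Knop, F.: Classification of multiplicity free symplectic representations, J. Algebra {\bf 301} (2006), 531-553

[Kon] Kononenko, N.: Affinizations of cotangent bundles of reductive group compactifications, arXiv:2612.34489

[L-X] Li, C., Xu, C.: Stability of valuations: higher rational rank, Peking Math. J. {\bf 1} (2018), 1-79

[Lo] Losev, I.: Algebraic Hamiltonian actions, Math. Z. {\bf 263} (2009), 685-723

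[Mu] Musta\c{t}\u{a}, M.: Singularities of pairs via jet schemes, J. Amer. Math. Soc. {\bf 15} (2002), 599-615

[Na 1] Namikawa, Y.: Equivalence of symplectic singularities, Kyoto J. Math. {\bf 53} (2013), 483-514

[Na 2] Namikawa, Y.: A characterization of nilpotent orbit closures among symplectic singularities, Math. Ann. {\bf 370} (2018), 811-818; and its sequel, Part II

[Na 3] Namikawa, Y.: Towards a characterization of toric hyperk\"ahler varieties among symplectic singularities II, arXiv:2603.27454

[N-O] Namikawa, Y., Odaka, Y.: Canonical torus action on symplectic singularities, arXiv:2503.15791

[Od 1] Odaka, Y.: Symplectic singularity as hyperK\"ahler cone, arXiv:2610.35510

[Od 2] Odaka, Y.: Compact moduli of Calabi-Yau cones and Sasaki-Einstein spaces, arXiv:2405.07939

[X-Z 1] Xu, C., Zhuang, Z.: Uniqueness of the minimizer of the normalized volume function, Camb. J. Math. {\bf 9} (2021), 149-176

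[X-Z 2] Xu, C., Zhuang, Z. (with an appendix by H. Guenancia): Stable degeneration, non-degenerate forms, and Kaledin's conjecture, arXiv:2606.02401

\end{document}
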